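\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Ent}{Ent}

\title{Krahn--Szeg\H{o} type inequalities for higher eigenvalues\\ and fractional nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V_d(k)$ be the least volume, counted in unit balls, that an open subset of $\R^d$ needs in order to have $k$ Dirichlet eigenvalues not exceeding the first eigenvalue of the unit ball. The Faber--Krahn and Krahn--Szeg\H{o} inequalities say that $V_d(1)=1$ and $V_d(2)=2$.
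First, we prove that $V_d(k)<k$ for all $k\ge3$ and $d\ge2$. This disproves, in every dimension $d\geq4$, the conjecture that three equal balls minimize the third eigenvalue.
Second, we prove a Krahn--Szeg\H{o} type inequality for all $k$: as $d\to\infty$, we have $V_d(k)\ge(1-o(1))\,e^2k/(k+54)$ uniformly in $k$. Both the constant $e^2$ and the order $1/k$ of the correction are sharp. Hence the ball asymptotically attains $V_d(k)$ whenever $k\to\infty$ and $k\le d+1$. In particular, the conjecture that the ball minimizes $\lambda_{d+1}$ holds up to a factor $1+o(1)$ in volume.

The first result comes from the signless Laplacian of the contact graph of a ball packing. The second comes from a nodal domain theorem in which the domains may overlap and the logarithm of their number is replaced by a mutual information.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a nonempty open set of finite volume $|\Omega|$. The eigenvalues of the problem
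\[
-\Delta u=\lambda u,\qquad u\in H^1_0(\Omega),
\]
are denoted by $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$. A basic question of spectral geometry asks how small $\lambda_k$ can be when the volume is prescribed. Let $B$ be the unit ball, and put
\[
V_d(k)=\inf_\Omega\frac{|\Omega|\,\lambda_k(\Omega)^{d/2}}{|B|\,\lambda_1(B)^{d/2}}.
\]
A disjoint union of $k$ equal balls shows that $V_d(k)\le k$. The Faber--Krahn and Krahn--Szeg\H{o} inequalities give equality for $k=1$ and $k=2$; see \cite{Henrot}. For $k\ge3$, minimizers exist among quasi-open sets \cite{BH,Bucur,MP}, but to our knowledge none has been identified in any dimension $d\geq 2$.

P\'olya's conjecture \cite{Polya} predicts a lower bound for $V_d(k)$ which is linear in $k$. It was recently proved for simply connected planar domains \cite{TW}, and it is known in general with smaller constants \cite{LY,WX}. Its slope, however, is $(2/e)^{d+o(d)}$. Unless $k$ is exponentially large in $d$, all these bounds are weaker than the Faber--Krahn inequality.

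The Krahn--Szeg\H{o} inequality is proved by applying the Faber--Krahn inequality to two nodal domains. Lin, Liu, Yin and You \cite{LLYY} carried this argument over to the second Dirichlet and adjacency eigenvalues of graphs. In both settings it stops at $k=2$, because a higher eigenfunction may still have only two nodal domains. This suggests the following problem.

\begin{problem}
For which $k$ and $d$ is $\lambda_k$ minimized by $k$ equal balls? When it is not, what replaces the Krahn--Szeg\H{o} inequality?
\end{problem}

For $k=3$, one ball is better than three equal balls if $d\le3$, and worse if $d\ge4$. Following the work of Wolf and Keller \cite{WK} and of Bucur and Henrot \cite{BH}, this comparison led to the next conjecture.

\begin{conjecture}[{see \cite[Open problem 8]{Henrot}}]\label{conj}
For $d\ge4$, the disjoint union of three equal balls minimizes $\lambda_3$ among sets of given volume.
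\end{conjecture}

Our first result disproves Conjecture~\ref{conj} in every dimension and settles the first half of the problem.

\begin{theorem}\label{thm:balls}
For all $d\ge2$ and $k\ge3$, we have $V_d(k)<k$.
\end{theorem}

It is also conjectured that the ball minimizes $\lambda_{d+1}$; see \cite{Henrot2}, and \cite{AO} for numerical work. Recall that $\lambda_2(B)=\dots=\lambda_{d+1}(B)$, and that $(\lambda_2(B)/\lambda_1(B))^{d/2}\to e^2$ as $d\to\infty$. Our main result shows that the volume $e^2$ is needed long before $k$ reaches $d+1$.

\begin{theorem}\label{thm:main}
There is a sequence $\varepsilon_d\to0$ such that the following statements hold.
\begin{enumerate}
\item[(1)] For every $k\ge1$ and every open set $\Omega\subset\R^d$ of finite volume,
\[
|\Omega|\left(\frac{\lambda_1(\Omega)+\dots+\lambda_k(\Omega)}k\right)^{d/2}
\ge(1-\varepsilon_d)\,\frac{e^2k}{k+54}\,|B|\,\lambda_1(B)^{d/2}.
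\]
In particular, $V_d(k)\ge(1-\varepsilon_d)\,e^2k/(k+54)$.
\item[(2)] For $k\le d+1$, the ball gives $V_d(k)\le(1+\varepsilon_d)e^2$.
\item[(3)] For every fixed $k\ge2$, we have $\limsup_{d\to\infty}V_d(k)\le e^{2-1/(k+1)}$.
\end{enumerate}
Consequently, $V_d(k)\to e^2$ whenever $k\to\infty$ and $k\le d+1$.
\end{theorem}

Thus the sequence $V_d(k)$, which begins with $1,2$, levels off at $e^2$ in high dimensions. In terms of eigenvalues, part (1) says that if $|\Omega|=|B|$, then
\[
\lambda_k(\Omega)\ge\lambda_2(B)-\Big(\frac{27}k+o(1)\Big)\big(\lambda_2(B)-\lambda_1(B)\big).
\]
For $k$ of order $d$, the constant $e^2$ can also be anticipated from Luttinger's heat trace inequality \cite{Luttinger}. That inequality suggests the bound $\exp(2\log k/\log d)$, which is trivial for $k=d^{o(1)}$. We use it only for the following coarser complement, which covers every index.

\begin{theorem}\label{thm:allk}
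There is an absolute constant $C$ such that, if $|\Omega|=|B|$, then
\[
\lambda_k(B)\le(1+Cd^{-1/3})\,\lambda_k(\Omega)\qquad\text{for all }k\ge1 .
\]
\end{theorem}

Minimizers of $\lambda_3$ were known to be connected for $d=2,3$ \cite{WK,BH}, and van den Berg and Iversen \cite{BI} bounded the number of components in general. Our theorems give the following.

\begin{corollary}\label{cor}
A minimizer of $\lambda_3$ is connected in every dimension $d\ge2$. For all sufficiently large $d$, so is a minimizer of $\lambda_k$ with $700\le k\le d+1$.
\end{corollary}

To prove Theorem~\ref{thm:main}, we split a vector of eigenfunctions into a continuum of overlapping nonnegative functions, and we show that the Faber--Krahn deficit controls the information carried by this splitting. Two ingredients have well-known precedents. The level set argument with a multiplier follows Bossel \cite{Bossel} and Daners \cite{Daners}. Rounding a spectral embedding with a Gaussian vector is familiar from higher-order Cheeger inequalities \cite{LRTV}, and Gaussian tilts also underlie stochastic localization \cite{Eldan}.

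Section 2 collects the tools. Section 3 treats contact graphs and proves Theorem~\ref{thm:balls}. Section 4 contains the fractional nodal domain theorem. In Section 5 we prove the remaining results, together with a lower bound for $V_d(3)$ and an inequality for subgraphs of the hypercube. Section 6 records what remains open.

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants. Except in Section 3, asymptotic notation refers to $d\to\infty$.

\subsection{Classical tools}

Write $\lambda^*=\lambda_1(B)$. If $j_\nu$ is the first positive zero of the Bessel function $J_\nu$, then $\lambda^*=j_{d/2-1}^2$ and $\lambda_2(B)=j_{d/2}^2$. The expansion $j_\nu=\nu+a_0\nu^{1/3}+O(\nu^{-1/3})$, where $a_0>0$ is a constant \cite[\S10.21(vii)]{DLMF}, gives
\begin{equation}\label{eq:bessel}
\lambda^*=\frac{d^2}4+O(d^{4/3}),\qquad
\lambda_2(B)-\lambda^*=(1+o(1))d,\qquad
\Big(\frac{\lambda_2(B)}{\lambda^*}\Big)^{d/2}\to e^2 .
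\end{equation}

\begin{lemma}[\cite{Luttinger,BLL}]\label{lem:lutt}
If $|\Omega|=|B|$, then $\sum_ie^{-t\lambda_i(\Omega)}\le\sum_ie^{-t\lambda_i(B)}$ for all $t>0$.
\end{lemma}

For a graph $G$, the least eigenvalue of the signless Laplacian is
\[
q(G)=\min_{|x|=1}\sum_{ij\in E(G)}(x_i+x_j)^2 .
\]
If $G$ is connected and contains an odd cycle, then $q(G)>0$.

\subsection{Radial profiles}

Throughout this subsection $|\Omega|=|B|$ and $d$ is large. Put
\[
b=\frac{d-1}2,\qquad \sigma=|\mathbb S^{d-1}|,\qquad U(r)=\frac{b(b-1)}{r^2}.
\]
A \emph{profile} is a nonnegative function $w\in H^1_0(0,1)$ with $\int_0^1w^2=1$. For a profile, define
\[
E(w)=\int_0^1(w'^2+Uw^2),\qquad P(w)=2b\int_0^1\frac{w^2}r,\qquad S(w)=\int_0^1w^2\log w^2 .
\]
The minimum of $E$ is $\lambda^*$. It is attained at a profile $w_0$, which is positive on $(0,1)$.

Let $g\in H^1_0(\Omega)$ be nonnegative with $\|g\|_2=1$, and let $g^*$ be its symmetric decreasing rearrangement. The profile of $g$ is $w(r)=\sigma^{1/2}r^bg^*(r)$. The P\'olya--Szeg\H{o} inequalities in $L^2$ and in $L^1$ read
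\begin{equation}\label{eq:PS}
\int|\nabla g|^2\ge E(w),\qquad \int|\nabla(g^2)|\ge P(w).
\end{equation}
Since $g$ and $g^*$ are equimeasurable,
\[
\Ent(g):=\int g^2\log g^2=S(w)-\log\sigma+2b\int_0^1w^2\log\frac1r .
\]
Put $\varphi(y)=y-1-\log y\ge0$ and $R(w)=2b\int_0^1w^2\varphi(1/r)$. Then
\begin{equation}\label{eq:ent}
P(w)=2b+\log\sigma+\Ent(g)-S(w)+R(w).
\end{equation}

The first lemma shows that $S$ is almost constant on profiles of almost minimal energy.

\begin{lemma}\label{lem:airy}
The following statements hold.
\begin{enumerate}
\item[(i)] If profiles $w=w^{(d)}$ satisfy $E(w)-\lambda^*=o(d^{4/3})$, then $S(w)=S(w_0)+o(1)$.
\item[(ii)] For every $\eta>0$ there is $C_\eta$ such that, for all large $d$ and all profiles $w$,
\[
S(w)\le S(w_0)+\eta+C_\eta d^{-4/3}(E(w)-\lambda^*).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\psi(x)=d^{-1/3}w(1-d^{-2/3}x)$, extended by zero to $(0,\infty)$. Then $\int\psi^2=1$ and $S(w)=\int\psi^2\log\psi^2+\frac23\log d$. Moreover,
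\[
A_d(\psi):=d^{-4/3}\big(E(w)-b(b-1)\big)=\int(\psi'^2+U_d\psi^2),
\]
where $U_d(x)=d^{-4/3}b(b-1)\big((1-d^{-2/3}x)^{-2}-1\big)$. We have $U_d(x)\ge(\frac12-o(1))x$, and $U_d(x)\to x/2$ locally uniformly. Hence $\min A_d$ tends to the lowest eigenvalue of the Airy form $\int_0^\infty(\psi'^2+x\psi^2/2)$ with $\psi(0)=0$.

Under the hypothesis of (i), the functions $\psi$ form a minimizing sequence for this form. Its lowest eigenvalue is simple and isolated, so $\psi$ converges to the positive ground state in the form norm. In particular, the convergence is uniform and $\int x\psi^2$ is bounded. For large $x$, distinguishing whether $\psi^2\ge e^{-\sqrt x}$ gives
\[
\psi^2|\log\psi^2|\le\sqrt x\,\psi^2+Ce^{-\sqrt x/2}.
\]
Thus the tails of $\int\psi^2\log\psi^2$ are uniformly small, and this integral converges to its value at the Airy ground state. The same applies to $w_0$, which proves (i).

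Let $\delta=d^{-4/3}(E(w)-\lambda^*)$. By (i), there is $\delta_\eta>0$ such that $S(w)\le S(w_0)+\eta$ if $\delta\le\delta_\eta$ and $d$ is large. For arbitrary $\delta$,
\[
\int\psi^2\log\psi^2\le\|\psi\|_\infty^2\le2\|\psi'\|_2\le1+A_d(\psi)\le C+\delta .
\]
So $S(w)\le S(w_0)+C+\delta$, and (ii) follows.
\end{proof}

Next we construct a truncation of the logarithmic derivative of $w_0$. Put $r_1=1-d^{-1/2}$ and $W=U-\lambda^*$. By \eqref{eq:bessel},
\begin{equation}\label{eq:W}
W(r)=b(b-1)(r^{-2}-1)+O(d^{4/3}).
\end{equation}

\begin{lemma}\label{lem:mult}
There is $\chi\in C^1[0,1]$ with $\chi\le Cd^{3/4}$ such that, uniformly over profiles with $E(w)\le d^2$,
\[
\int_0^1(U-\chi'-\chi^2)w^2\ge\lambda^*+\frac12\int_0^{r_1}Ww^2-o(1).
\]
\end{lemma}

\begin{proof}
The function $W$ is decreasing and $W(1)<0$. By \eqref{eq:W}, its zero is $r_2=1-O(d^{-2/3})$, and
\[
cd^{3/2}\le W\le Cd^{3/2}\quad\text{on }[1-2d^{-1/2},\,1-\tfrac12d^{-1/2}].
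\]
Since $w_0''=Ww_0$, the function $w_0$ is convex and increasing on $[0,r_2]$ and concave on $[r_2,1]$. Let $\epsilon=w_0(r_1)$. Comparison with a hyperbolic cosine on $[r_1,1-\frac12d^{-1/2}]$ yields
\begin{equation}\label{eq:eps}
\epsilon\le2e^{-cd^{1/4}}w_0(r_2).
\end{equation}

The function $y=w_0'/w_0$ satisfies $y'=W-y^2$. Choose $M=O(d^{3/4})$ with $M\ge d^{3/4}$ and $M^2\ge2W$ on $[1-2d^{-1/2},1]$. In this interval, $y'\le-y^2/2$ wherever $y\ge M$. If $y(r)\ge M$ for some $r\ge r_1$, then $y$ would blow up within distance $2/M<d^{-1/2}$ to the left of $r$. This is impossible because $w_0>0$ there. Hence $y\le M$ on $[r_1,1)$.

Define $\chi=w_0'/(w_0+\epsilon)$. Then $\chi\le M$ on $[r_1,1]$. On $[0,r_1]$, convexity gives $\chi\le w_0'(r_1)/\epsilon=y(r_1)\le M$. Also
\[
U-\chi'-\chi^2=\lambda^*+W\frac\epsilon{w_0+\epsilon}.
\]
The last term is at least $W/2$ on $(0,r_1]$ and is nonnegative on $[r_1,r_2]$. On $[r_2,1]$ we have
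\[
|W|\le d^2,\qquad w_0(r)\ge(1-r)w_0(r_2),\qquad w(r)^2\le(1-r)E(w).
\]
By \eqref{eq:eps}, the last term contributes at least $-2d^4e^{-cd^{1/4}}=o(1)$ on this interval.
\end{proof}

\section{Contact graphs and unions of balls}

In this section $d\ge2$ is fixed. Consider a packing of $k$ unit balls with centers $z_1,\dots,z_k$. Its \emph{contact graph} $G$ has an edge $ij$ whenever $|z_i-z_j|=2$. For small $a>0$, let $B_i$ be the open unit ball centered at $\sqrt{1-a^2}\,z_i$, and put $\Omega_a=\bigcup_iB_i$. Every contact point is thereby replaced by a window of radius $a$.

\begin{theorem}\label{thm:contact}
There is $c_d>0$ such that, as $a\to0$,
\[
\lambda_k(\Omega_a)\le\lambda^*-c_d\,q(G)\,a^d+o(a^d).
\]
\end{theorem}

\begin{proof}
Let $u_i$ be the positive normalized first eigenfunction of $B_i$, extended by zero. Its gradient has a constant length $p>0$ on $\partial B_i$. Put
\[
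Q(u,v)=\int(\nabla u\cdot\nabla v-\lambda^*uv).
\]
By Green's formula,
\begin{equation}\label{eq:green}
Q(u_i,v)=-p\int_{\partial B_i}v\qquad\text{for all }v\in H^1(\R^d).
\end{equation}
Thus $Q(u_i,u_i)=0$. If $i\neq j$ are not adjacent, then $B_i$ and $B_j$ are disjoint for small $a$, and $Q(u_i,u_j)=0$. If they are adjacent, the cap $\partial B_i\cap B_j$ has area $O(a^{d-1})$ and lies within distance $O(a^2)$ of $\partial B_j$. Hence $u_j=O(a^2)$ on the cap, and
\begin{equation}\label{eq:uu}
Q(u_i,u_j)=O(a^{d+1}).
\end{equation}

For an edge $e=ij$, let $m_e$ be the midpoint of the centers of $B_i$ and $B_j$. The ball of radius $a$ about $m_e$ lies in $B_i\cup B_j$. Indeed, the squared distance from any of its points to the nearer center is less than $a^2+(1-a^2)$. For small $a$, these small balls are pairwise disjoint, and each of them avoids the closures of the other $B_l$.

Fix a nonzero radial function $0\le\zeta\in C_c^\infty(B)$, and put
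\[
\zeta_e(x)=a\,\zeta\Big(\frac{x-m_e}a\Big),\qquad
A_1=\int|\nabla\zeta|^2,\qquad A_2=\int_{\{x_1=0\}}\zeta>0 .
\]
After magnification by $1/a$ about $m_e$, the spheres $\partial B_i$ and $\partial B_j$ converge to a hyperplane through the origin. By scaling and \eqref{eq:green},
\begin{equation}\label{eq:uz}
Q(\zeta_e,\zeta_e)=(A_1+o(1))a^d,\qquad Q(u_i,\zeta_e)=-(pA_2+o(1))a^d\quad(i\in e).
\end{equation}
All other products involving a function $\zeta_e$ vanish.

For $x\in\R^k$, consider
\[
f_x=\sum_ix_iu_i+\frac{pA_2}{A_1}\sum_{e=ij\in E(G)}(x_i+x_j)\zeta_e\in H^1_0(\Omega_a).
\]
Then $\|f_x\|_2^2=(1+o(1))|x|^2$, so these functions form a space of dimension $k$. By \eqref{eq:uu} and \eqref{eq:uz},
\[
Q(f_x,f_x)=-\frac{p^2A_2^2}{A_1}\,a^d\sum_{ij\in E(G)}(x_i+x_j)^2+o(a^d)|x|^2 .
\]
The min-max principle gives the theorem with $c_d=p^2A_2^2/A_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:balls}]
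Take $k$ centers in a planar triangular lattice of side $2$ so that $G$ is connected and contains a triangle. Then $q(G)>0$. For small $a$, Theorem~\ref{thm:contact} gives $\lambda_k(\Omega_a)<\lambda^*$, while $|\Omega_a|<k|B|$.
\end{proof}

A window lowers the energy unless the function has opposite amplitudes in the two balls. With two balls, the second eigenfunction can have opposite amplitudes, in agreement with the Krahn--Szeg\H{o} inequality. Around an odd cycle no nonzero choice of amplitudes is opposite at every window.

\section{The fractional nodal domain theorem}

\subsection{Fractional nodal domains}

Call $F:\Omega\to\R^m$ a \emph{spectral map} if its components are finite linear combinations of Dirichlet eigenfunctions and $\int|F|^2=1$.

\begin{definition}\label{def}
A \emph{fractional nodal decomposition} of $F$ is a measurable family of nonnegative functions $g_s\in H_0^1(\Omega)$, indexed by a measure space with $\sigma$-finite measure $\pi$, such that almost everywhere in $\Omega$,
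\[
\int g_s^2\,d\pi(s)=|F|^2,\qquad \int|\nabla g_s|^2\,d\pi(s)\le|\nabla F|^2 .
\]
Put $p_s=\|g_s\|_2^2$, and discard the indices with $p_s=0$. The \emph{information} of the decomposition is
\[
I=\iint g_s^2\log\frac{g_s^2}{p_s|F|^2}\,dx\,d\pi(s)\ge0 .
\]
\end{definition}

This is the mutual information of $x$ and $s$ under the probability measure $g_s(x)^2\,dx\,d\pi(s)$.

\begin{example}
If $F$ is a single eigenfunction, the restrictions of $|F|$ to its nodal domains form such a decomposition. For $\ell$ nodal domains of equal $L^2$ mass, $I=\log\ell$.
\end{example}

\begin{theorem}\label{thm:nodal}
Fix $K>0$. If $F$ is a spectral map on $\Omega$ with a fractional nodal decomposition of information $I$, then
\[
\frac{|\Omega|}{|B|}\left(\frac1{\lambda^*}\int|\nabla F|^2\right)^{d/2}\ge\exp\big(\min\{I,K\}-o(1)\big).
\]
The error term depends only on $d$ and $K$.
\end{theorem}

Every $g_s$ may be positive on all of $\Omega$, so the Faber--Krahn inequality gains nothing from the supports. The proof uses the level sets of the functions $g_s$ instead.

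\subsection{Proof of Theorem \ref{thm:nodal}}

By scaling, assume that $|\Omega|=|B|$. Put $\Lambda=\int|\nabla F|^2$. We may assume that
\begin{equation}\label{eq:near}
\Lambda\le e^{2K/d}\lambda^*=\lambda^*+O(d).
\end{equation}
Let $w$ be the profile of $|F|$, so that $E(w)\le\Lambda$. Define
\[
D=2\int|F|\,|\nabla F|-P(w).
\]
We bound $\Lambda-\lambda^*$ from below in terms of $D$, and then $D$ in terms of $I$.

\medskip\noindent\textbf{Step 1. The level sets of $|F|$.}
Put $h=|F|^2$, and let $\rho(t)$ be the radius of a ball with the same volume as $\{h>t\}$. The function $h$ is real analytic in $\Omega$. It is not a positive constant on any component, since $|F|\in H_0^1(\Omega)$. Thus $\{h=t\}$ is a null set for every $t>0$, and $\rho(h^*(x))=|x|$ almost everywhere on $\{h^*>0\}$.

Let $\theta$ be a nonnegative Borel function. Equimeasurability gives the first relation below, and the coarea formula with the isoperimetric inequality gives the second:
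\begin{align}
\int\theta(\rho(h))\,h&=\int_0^1\theta\,w^2,\label{eq:l1}\\
\int\theta(\rho(h))\,|\nabla h|&\ge\int_B\theta(|x|)\,|\nabla h^*|
=\int_0^1\theta\Big(\frac{2b}rw^2-(w^2)'\Big).\label{eq:l2}
\end{align}

Take $\chi$ from Lemma~\ref{lem:mult} and put $\beta(r)=b/r-\chi(r)$. Then $\beta\ge\beta_0:=b-Cd^{3/4}>0$. With $\beta$ evaluated at $\rho(h)$, we have pointwise
\[
|\nabla F|^2\ge2\beta|F||\nabla F|-\beta^2h
\ge2\beta_0|F||\nabla F|+(\beta-\beta_0)|\nabla h|-\beta^2h .
\]
Integrate this over $\{h>0\}$. Apply \eqref{eq:l1} to $\beta^2$ and \eqref{eq:l2} to $\beta-\beta_0$, and integrate by parts. The boundary terms vanish because $w\in H^1_0(0,1)$. We obtain
\[
\Lambda\ge\beta_0D+\int_0^1\Big(\frac{2b\beta}r+\beta'-\beta^2\Big)w^2
=\beta_0D+\int_0^1(U-\chi'-\chi^2)w^2 .
\]
By Lemma~\ref{lem:mult},
\begin{equation}\label{eq:step1}
\Lambda-\lambda^*\ge\beta_0D+\frac12\int_0^{r_1}Ww^2-o(1).
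\end{equation}

\medskip\noindent\textbf{Step 2. The level sets of the functions $g_s$.}
Let $w_s$ be the profile of $g_s/\sqrt{p_s}$. Note that $p_s\,d\pi$ is a probability measure. Definition~\ref{def}, the Cauchy--Schwarz inequality and \eqref{eq:PS} give
\[
2\int|F||\nabla F|\ge\iint|\nabla(g_s^2)|\,dx\,d\pi\ge\int P(w_s)\,p_s\,d\pi,
\qquad
\Lambda\ge\int E(w_s)\,p_s\,d\pi .
\]
By the second inequality, \eqref{eq:near} and Lemma~\ref{lem:airy}(ii), for every $\eta>0$,
\[
\int S(w_s)\,p_s\,d\pi\le S(w_0)+\eta+C_\eta\,O(d^{-1/3}).
\]
Lemma~\ref{lem:airy}(i) gives $S(w)=S(w_0)+o(1)$. Therefore $\int S(w_s)\,p_s\,d\pi\le S(w)+o(1)$. By the definition of $I$,
\begin{equation}\label{eq:chain}
\int\Ent\big(g_s/\sqrt{p_s}\big)\,p_s\,d\pi=\Ent(|F|)+I .
\end{equation}
Now apply \eqref{eq:ent} to $w$ and to every $w_s$. Since $R(w_s)\ge0$, it follows that
\begin{equation}\label{eq:step2}
D\ge I-R(w)-o(1).
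\end{equation}

\medskip\noindent\textbf{Step 3. The remainder $R(w)$.}
Write $y=1/r$, so that $\beta_0R(w)\le2b^2\int_0^1\varphi(y)w^2$. For $y\ge1$ we have $8\varphi(y)\le y^2-1$, because the difference vanishes at $y=1$ and has derivative $2(y-2)^2/y$.

On $(0,r_1]$, formula \eqref{eq:W} gives $W=(1+o(1))b^2(y^2-1)$ uniformly. Hence $2b^2\varphi(y)\le W/2$ there. On $[r_1,1]$, we have $\varphi(y)\le(y-1)^2/2\le d^{-1/2}(y^2-1)$. Moreover,
\[
b(b-1)\int_0^1(y^2-1)w^2\le E(w)-b(b-1)=O(d^{4/3}).
\]
Consequently,
\begin{equation}\label{eq:step3}
\beta_0R(w)\le\frac12\int_0^{r_1}Ww^2+O(d^{5/6}).
\end{equation}

Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} gives $\Lambda-\lambda^*\ge\beta_0I-o(d)$. In particular, $I=O(1)$ by \eqref{eq:near}. Since $\beta_0\sim d/2$ and $\lambda^*\sim d^2/4$, we conclude that $\frac d2\log(\Lambda/\lambda^*)\ge I-o(1)$. \qed

\section{Applications}

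\subsection{The Krahn--Szeg\H{o} type inequality}

\begin{lemma}\label{lem:gauss}
Let $u_1,\dots,u_k$ be orthonormal real eigenfunctions and $F=k^{-1/2}(u_1,\dots,u_k)$. Then $F$ has a fractional nodal decomposition with $I\ge2-\log(1+54/k)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the standard Gaussian measure on $\R^k$. Where $F\ne0$, put $n=F/|F|$ and
\begin{equation}\label{eq:gs}
g_s=|F|\,e^{\langle n,s\rangle-1},
\end{equation}
and put $g_s=0$ elsewhere. This is a Lipschitz function of $F$ which vanishes at $F=0$, so $g_s\in H^1_0(\Omega)$.

For fixed $n$, the measure $e^{2\langle n,s\rangle-2}d\pi(s)$ is the Gaussian probability measure with mean $2n$ and identity covariance. Thus $\int g_s^2\,d\pi=|F|^2$. Under this measure $\langle\partial_in,s\rangle$ has mean zero and variance $|\partial_in|^2$, because $\partial_in\perp n$. Since
\[
\partial_ig_s=e^{\langle n,s\rangle-1}\big(\partial_i|F|+|F|\langle\partial_in,s\rangle\big),
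\]
we get
\[
\int|\nabla g_s|^2d\pi=\big|\nabla|F|\big|^2+|F|^2|\nabla n|^2=|\nabla F|^2 .
\]
On $\{F=0\}$ both sides vanish almost everywhere. So $(g_s)$ is a fractional nodal decomposition.

Under the same Gaussian measure, $\log(g_s^2/|F|^2)=2\langle n,s\rangle-2$ has mean $2$. By Jensen's inequality,
\[
I=2-\int p_s\log p_s\,d\pi\ge2-\log\int p_s^2\,d\pi .
\]
Let $x,x'$ be independent points with density $|F|^2$, and put $T=\langle n(x),n(x')\rangle$. A Gaussian integration gives $\int p_s^2\,d\pi=\mathbb E\,e^{4T}$.

Orthonormality says that $\mathbb E\,nn^{\top}$ is $1/k$ times the identity. Hence $\mathbb E\,T^2=1/k$ and $\mathbb E\,T=|\mathbb E\,n|^2\le1/k$. As $e^{4t}\le1+4t+(e^4-5)t^2$ for $|t|\le1$, we obtain
\[
\mathbb E\,e^{4T}\le1+\frac{e^4-1}k\le1+\frac{54}k.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
For (1), apply Lemma~\ref{lem:gauss} to the first $k$ eigenfunctions, and then Theorem~\ref{thm:nodal} with $K=2$. Part (2) follows from \eqref{eq:bessel}.

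For (3), put $m=k-1$ and let $d\ge m$. Take normalized eigenfunctions $v_0,\dots,v_m$ of $B$, where $v_0$ is the first one and $v_i=f(|x|)x_i$ belongs to $\lambda_2(B)$. The Fourier transform of $v_0$ is radial, and that of $v_i$ is a radial function times $\xi_i$. Averaging over spheres gives
\[
\sum_{l\le m}\|\partial_lv_0\|_2^2=\frac md\lambda^*,\qquad
\sum_{l\le m}\|\partial_lv_i\|_2^2=\frac{m+2}{d+2}\lambda_2(B)\quad(1\le i\le m).
\]
Stretch $B$ and these functions by the factor $\tau=(1+2/m)^{1/2}$ in the first $m$ coordinates. By parity, the stretched functions are orthogonal both in $L^2$ and for the Dirichlet form. Since $1-\tau^{-2}=2/(m+2)$, the Rayleigh quotient is at most $\lambda^*$ for $i=0$ and equals $\frac d{d+2}\lambda_2(B)$ for $i\ge1$. The volume is multiplied by $\tau^m$. By \eqref{eq:bessel},
\[
\limsup_{d\to\infty}V_d(k)\le e\,(1+2/m)^{m/2}\le e^{2-1/(m+2)},
\]
where we used $\log(1+x)\le x-x^2/(2+2x)$ for $x\ge0$.
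\end{proof}

\subsection{The third eigenvalue}

For small $k$, other decompositions improve on Lemma~\ref{lem:gauss}. We give one for $k=3$, where the Krahn--Szeg\H{o} inequality only yields $V_d(3)\ge2$.

\begin{proposition}\label{prop:three}
For all sufficiently large $d$, we have $2.4<V_d(3)<3$.
\end{proposition}

\begin{proof}
The upper bound is Theorem~\ref{thm:balls}. Let $u=(u_1,u_2,u_3)$ consist of the first three orthonormal eigenfunctions. For $v\in\mathbb S^2$, let $F_v$ be the projection of $u/\sqrt2$ onto $v^\perp$. Then $v\mapsto\int|F_v|F_v$ is a continuous tangent vector field on $\mathbb S^2$, so it vanishes at some $v$.

Identify this plane $v^\perp$ with $\mathbb C$ and write $F=F_v=|F|e^{i\vartheta}$. This is a spectral map with $\int|\nabla F|^2\le\lambda_3(\Omega)$. Put $\nu_j=\int|F|^2e^{ij\vartheta}$. Then $\nu_1=0$ by the choice of $v$, and $\nu_2=0$ by orthonormality.

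Let $\gamma$ be the density, with respect to the uniform probability measure on the circle, of a centered normal variable of variance $1/4$ reduced modulo $2\pi$. Reduction modulo $2\pi$ increases neither Fisher information nor differential entropy. Therefore, with all integrals over the circle taken for the uniform probability measure,
\[
\int\big((\sqrt\gamma)'\big)^2\le1,\qquad \int\gamma\log\gamma\ge\tfrac12\log(8\pi/e).
\]
By the first inequality, $g_s=|F|\sqrt{\gamma(s-\vartheta)}$ is a fractional nodal decomposition. Parseval's identity gives
\[
\int p_s^2=\sum_{j\in\mathbb Z}|\nu_j|^2e^{-j^2/4}\le1+2\sum_{j\ge3}e^{-j^2/4}<1.26 .
\]
As in Lemma~\ref{lem:gauss}, it follows that $e^I\ge\sqrt{8\pi/e}/1.26>2.41$. Now apply Theorem~\ref{thm:nodal}.
\end{proof}

\subsection{Connectedness of minimizers}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
We use the argument of Wolf and Keller \cite{WK}. Suppose that a minimizer $\Omega$ of $\lambda_k$ is a disjoint union of two open sets $\Omega_1,\Omega_2$ of positive volume. Each of them contributes to the first $k$ eigenvalues, since otherwise one could be deleted. If $\Omega_1$ contributes $i$ of them, then
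\[
V_d(k)\ge V_d(i)+V_d(k-i).
\]
For $k=3$ the right side equals $3$, contrary to Theorem~\ref{thm:balls}. For $700\le k\le d+1$, one of $i$ and $k-i$ is at least $350$. By Theorem~\ref{thm:main}, the right side is at least $1+\frac{350}{404}e^2-o(1)$, while the left side is at most $e^2+o(1)$. This is impossible for large $d$, because $54e^2<404$.
\end{proof}

The same proof applies to quasi-open sets. Indeed, such a set lies in an open set of almost the same volume, so the infimum $V_d(k)$ does not change.

\subsection{Eigenvalues of arbitrary index}

\begin{proof}[\bf Proof of Theorem \ref{thm:allk}]
Put $\omega=\lambda_k(\Omega)^{1/2}$. On $H^1_0(B)$ we have $-\Delta\ge-\Delta+\omega^2(|x|^2-1)$. Lemma~\ref{lem:lutt}, the min-max principle and the spectrum of the harmonic oscillator give
\[
ke^{-t\omega^2}\le e^{t\omega^2}(2\sinh\omega t)^{-d}.
\]
With $z=e^{-2\omega t}$, this becomes
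\[
k\le z^{-(\omega-d/2)}(1-z)^{-d}\qquad(0<z<1).
\]
Letting $z\to0$ shows that $\omega\ge d/2$. Take $\ell=\lfloor\omega-d/2\rfloor+1$ and $z=\ell/(\ell+d)$. By Stirling's formula,
\[
k\le\frac{(\ell+d)^{\ell+d}}{\ell^\ell d^d}\le C\sqrt d\binom{\ell+d}d\le N\binom{\ell+d-1}{d-1}
\]
for an integer $N\le C'\omega/\sqrt d$, where $C'$ is absolute.

The spherical harmonics $Y$ of degree at most $\ell$ span a space of dimension at least $\binom{\ell+d-1}{d-1}$. Let $\delta=d^{-1/3}$. Consider the span of the functions $r^{-b}f(r)Y$, where $f$ is one of the first $N$ Dirichlet eigenfunctions of the interval $(1-\delta,1)$. This is a subspace of $H^1_0(B)$ of dimension at least $k$. In degree $l$, the radial potential is $(l+b)(l+b-1)/r^2$. Therefore
\[
\lambda_k(B)\le\frac{(\omega+1)^2}{(1-\delta)^2}+\frac{\pi^2N^2}{\delta^2}\le(1+Cd^{-1/3})\,\omega^2 .\qedhere
\]
\end{proof}

\subsection{Subgraphs of the hypercube}

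The decomposition \eqref{eq:gs} also works on graphs. For $A\subset\{0,1\}^m$, let $\lambda_i(A)$ be the eigenvalues of the form $\mathcal D(g)=\sum_{xy}|g(x)-g(y)|^2$ on functions vanishing outside $A$. The sum runs over the edges of the hypercube.

\begin{corollary}
For every $A\subset\{0,1\}^m$ and $1\le k\le|A|$,
\[
\frac1k\sum_{i=1}^k\lambda_i(A)\ge\log\frac{2^m}{|A|}+2-\log\Big(1+\frac{54}k\Big).
\]
\end{corollary}

\begin{proof}
Define $F$ and $g_s$ as in Lemma~\ref{lem:gauss}, using counting measure. The estimate of $I$ is unchanged. Since $e^{t-1}\ge t$,
\[
\int g_s(x)g_s(y)\,d\pi=|F(x)||F(y)|\,e^{\langle n(x),n(y)\rangle-1}\ge\langle F(x),F(y)\rangle .
\]
Thus $\int\mathcal D(g_s)\,d\pi\le\mathcal D(F)$. Gross's inequality \cite{Gross} states that $\mathcal D(g)\ge\sum g^2\log(2^mg^2)$ whenever $\sum g^2=1$. Apply it to $g_s/\sqrt{p_s}$ and use \eqref{eq:chain}. This gives
\[
\mathcal D(F)\ge I+\sum|F|^2\log(2^m|F|^2)\ge I+\log(2^m/|A|),
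\]
where the last step is Jensen's inequality.
\end{proof}

The constant $2$ cannot be increased, as the whole cube with $k=m+1\to\infty$ shows.

\section{Concluding remarks}

Theorem~\ref{thm:main} is asymptotic. We have not proved that the ball is an exact minimizer of $\lambda_{d+1}$ in any dimension, and our results do not decide whether the disk minimizes $\lambda_3$.

Theorem~\ref{thm:balls} gives no improvement over three balls that is uniform in $d$. We expect that $V_d(3)\to3$, so that Conjecture~\ref{conj} would be false in each dimension but true in the limit. Proposition~\ref{prop:three} is a partial result in this direction.

Finally, the higher eigenvalues of the ball suggest that $V_d(k)\to e^{2j}$ whenever $j$ is fixed, $k/d^{j-1}\to\infty$ and $k\le\binom dj$. Theorem~\ref{thm:main} is the case $j=1$.

\end{document}
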